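# Every Set in NP Has a Diophantine Representation with Small Solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every set $S\subseteq\mathbb N$ in NP there is an integer polynomial $P$ such that the equation $P(a,\mathbf y)=0$ has no solution when $a\notin S$, and has a solution of bit size polynomial in that of $a$ when $a\in S$. This establishes the conjecture $\mathrm D=\mathrm{NP}$ of *[Adleman and Manders, FOCS, 1976]*. More generally, the Davis–Putnam–Robinson–Matiyasevich theorem holds with solutions whose bit size is polynomial in the size of the input and the running time of the simulated machine.

The proof defines bitwise conjunction using a fixed number of unknowns of polynomial size. It has two main steps. The first obtains the logarithm, to exponential precision, by convolving two smoothed square waves. The second uses partial fractions to convert the prime divisors of one integer into the digits of another. As a consequence, existential Presburger arithmetic with two multiplicative parameters and small solutions captures NP exactly, while one parameter does not suffice.

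## 1 Introduction

A feasible integer linear program has a solution of polynomial bit size [11]. This small-solution property survives some non-linearity. Gurari and Ibarra [13] allowed the right-hand sides to be rational functions of one unknown. Mansutti and Starchak [22] proved it for all existential formulae of *one-parametric Presburger arithmetic*, in which one distinguished unknown $t$ may multiply the others. Every set defined by such a formula is therefore in NP. At the other extreme, arbitrary polynomial equations define all recursively enumerable sets [9, 23], but the known constructions produce enormous solutions even for easy sets.

This paper determines which sets can be defined when arbitrary non-linearity is allowed and solutions must remain small. The question is due to Adleman and Manders [1, 2]. Write $\langle a\rangle$ for the bit size of $a$. Their class $\mathrm D$ consists of the sets $S\subseteq\mathbb N$ for which there are integer polynomials $P$ and $p$ with
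$$a\in S\iff \exists y_1,\dots,y_m\in\mathbb N:\ \ P(a,y_1,\dots,y_m)=0\ \land\ \textstyle\bigwedge_i\langle y_i\rangle\le p(\langle a\rangle).$$
Clearly $\mathrm D\subseteq\mathrm{NP}$, and they conjectured equality. They also showed that $\mathrm D$ contains NP-complete problems [21]. This does not settle the conjecture, because the reduction to a complete problem must itself be expressed by one fixed equation.

**Example 1.** The composite numbers are in $\mathrm D$, by the equation $a=(y_1+2)(y_2+2)$. The primes are in NP [26] and have an explicit Diophantine representation [18]. However, that representation rests on Wilson's theorem, and its solutions have bit size at least exponential in $\langle a\rangle$. ◁

Earlier work comes close to the conjecture in three ways.

- Every set in NP has a Diophantine representation with solutions of *exponential* bit size [1].
- Polynomial bit size suffices if a bounded *universal quantifier* is allowed (Hodgson and Kent [15]), or if *bitwise conjunction* is added to the ring operations (Jones and Matiyasevich [17]). Pollett [25] gives a further sufficient condition for $\mathrm D=\mathrm{NP}$.
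- Particular relations, notably exponentiation, are in $\mathrm D$ [2]. Lipmaa [19] develops this line for use in zero-knowledge arguments.

Recent refinements of the Davis–Putnam–Robinson–Matiyasevich theorem concern the number of unknowns [28] and the number of solutions [24]. The NEXP-hardness of existential Presburger arithmetic with divisibility [3] concerns formulae that grow with the input. To our knowledge, the conjecture has remained open. We prove it in a strong form, in which the equation is correct even when the bound on the unknowns is dropped.

**Theorem 2.** *For every non-deterministic Turing machine $\mathcal M$ there are a polynomial $P\in\mathbb Z[a,y_1,\dots,y_m]$ and a constant $c$ such that, for every $a\in\mathbb N$ given to $\mathcal M$ in binary:*

1. *if $\mathcal M$ does not accept $a$, then $P(a,\mathbf y)=0$ has no solution in $\mathbb N^m$;*
2. *if $\mathcal M$ accepts $a$ in $\tau$ steps, then $P(a,\mathbf y)=0$ has a solution in $\mathbb N^m$ of bit size at most $(\langle a\rangle+\tau+2)^c$.*

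*In particular, $\mathrm D=\mathrm{NP}$.*

Thus membership in any set of NP, primality included, has certificates of polynomial length that are checked by a constant number of additions and multiplications.

Say that a formula $\varphi(a,\mathbf y)$ *represents $S$ with small solutions* if it has no solution for $a\notin S$, and has one of bit size polynomial in $\langle a\rangle$ for $a\in S$. Theorem 2 gives a converse to the NP upper bound of [22], at the price of one more parameter.

**Theorem 3.** *There is an absolute constant $m_0$ such that the following are equivalent for every $S\subseteq\mathbb N$:*

1. *$S$ is in* NP;
2. *$S$ is represented with small solutions by one equation of degree at most $4$ in at most $m_0$ unknowns;*
3. *$S$ is represented with small solutions by a system of inequalities in at most $m_0$ unknowns $s,t,\mathbf x$ that is linear in $(a,\mathbf x)$, with coefficients in $\mathbb Z[s,t]$.*

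*If $\mathbb Z[s,t]$ is replaced by $\mathbb Z[t]$, then some set in* P *has no representation as in Item 3, whatever the number of unknowns.*

**Future work.** We do not optimise the constants $c$ and $m_0$. It would be interesting to know whether solutions of nearly linear size in $\langle a\rangle+\tau$ are possible. We also do not control the number of solutions. A representation that is both small and single-fold, in the sense of [24], would give a Diophantine characterisation of #P.

## 2 Preliminaries

We put $\langle x\rangle=\lceil\log_2(|x|+1)\rceil+1$. For $q\ge1$, we write $x\bmod q$ for the residue in $[0,q)$ and $\operatorname{rem}(x,q)$ for the residue in $(-q/2,q/2]$. The bitwise conjunction of $x,y\in\mathbb N$ is $x\mathbin{\&}y$. For a polynomial $F$, the sum of the absolute values of its coefficients is $\|F\|$, and the coefficient of $X^k$ is $[X^k]F$. Finally, $(X)_k=X(X-1)\cdots(X-k+1)$.

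**Concise relations.** Each argument of a relation is declared *long* or *short*. Long arguments range over $\mathbb Z$ and short ones over $\mathbb N$. The *weight* of a tuple is $2$, plus the bit sizes of its long entries, plus the values of its short entries. Arguments are long unless stated otherwise. "Polynomially bounded" always refers to the weight.

**Definition 4.** A relation $R(\mathbf x)$ is *concise* if there is an integer polynomial $P(\mathbf x,\mathbf y)$ such that $P(\mathbf x,\mathbf y)=0$ has no integer solution $\mathbf y$ when $R(\mathbf x)$ fails, and has one of polynomially bounded bit size when $R(\mathbf x)$ holds. A function is *concise* if its values have polynomially bounded bit size and, on its domain, its graph agrees with a concise relation.

Polynomial equations are concise. So are inequalities, by the four-square theorem, and coprimality, by Bézout's identity. Sums of squares and products of polynomials give the following closure rules.

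- Conjunctions and disjunctions of concise relations are concise.
- If $R(\mathbf x,z)$ is concise, so is $\exists z\,R(\mathbf x,z)$, provided that whenever some $z$ exists there is one of polynomially bounded weight.
- Concise functions can be composed, and substituted into concise relations, provided that arguments stay in the domains and values passed as short arguments are polynomially bounded.

In particular, divisibility, integer division and both remainder functions are concise. Every construction below applies these rules a fixed number of times.

**Families of polynomials.** We handle long lists of numbers as coefficients of polynomials.

**Definition 5.** Consider a family of integer polynomials $F_{\mathbf x}$ in a fixed number of variables, indexed by tuples $\mathbf x$ of long and short arguments. The family is *tame* if $\deg F_{\mathbf x}$ and $\langle\|F_{\mathbf x}\|\rangle$ are polynomially bounded. It is *accessible* if, in addition, the evaluation map $(\mathbf x,\mathbf z)\mapsto F_{\mathbf x}(\mathbf z)$ is concise, with $\mathbf z$ long.

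**Pell equations.** For $A\ge2$ let $\alpha=A+\sqrt{A^2-1}$. For $n\in\mathbb Z$, define integers $\chi_A(n)$ and $\psi_A(n)$ by $\alpha^n=\chi_A(n)+\psi_A(n)\sqrt{A^2-1}$. We use three standard facts; see [8].

- **(P1)** The solutions of $x^2-(A^2-1)y^2=1$ in positive integers are the pairs $(\chi_A(n),\psi_A(n))$ with $n\ge1$.
- **(P2)** For $n\ge1$, we have $(2A-1)^{n-1}\le\psi_A(n)\le(2A)^{n-1}$.
- **(P3)** For $n\ge1$ and $m\in\mathbb Z$, if $\psi_A(n)^2\mid\psi_A(m)$ then $\psi_A(n)\mid m$.

## 3 Outline of the construction

The classical definition of bitwise operations uses the fact that $x\mathbin{\&}y=x$ exactly when $\binom yx$ is odd. It reads this coefficient from the base $t$ expansion of $(t+1)^y$, a number with exponentially many digits. Our construction avoids such numbers and has three components.

**Powers with short exponents.** The first component is the following lemma.

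**Lemma 6.** *The function $(x,k)\mapsto x^k$, with $k$ short, is concise.*

Exponentiation is known to be in $\mathrm D$ [2]. Conciseness also requires that no large solution certify a wrong value, so we give a proof in Section 4. That section then shows that accessible families are closed under division with remainder and coefficientwise products.

**The binomial series with a long exponent.** We cannot afford $(1+Z)^x$ for long $x$, but we can define its first coefficients.

**Lemma 7.** *The family $B_k(X,Z)=k!\sum_{j=0}^k\binom Xj Z^j$, with $k$ short, is accessible.*

The idea is to guess an approximation of $(1+1/t)^x$ and check it by taking logarithms. Section 5 constructs the required approximation of the logarithm. It then uses Lemma 7 to sum an accessible polynomial over a short range of arguments.

**From prime divisors to digits.** An integer encodes a list of bits through the small primes that divide it. Every integer is a valid code of this kind, so no universal quantifier is needed to check validity. Section 6 converts this code into positional notation and obtains:

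**Lemma 8.** *The function $(x,y)\mapsto x\mathbin{\&}y$ on $\mathbb N^2$ is concise.*

Given these lemmas, the main theorem follows by a standard encoding of computations, in the spirit of [17].

*Proof of Theorem 2.* Simulate $\mathcal M$, with polynomial slowdown, by a deterministic one-tape machine. Its initial tape consists of a start cell, the binary digits of $a$ (least significant first, possibly padded with zeros), and then symbols $0'$ and $1'$. The primed symbols serve as blanks and dictate the non-deterministic choices.

Let $\Omega$ be the set of cell contents, each a tape symbol with an optional state, together with a border symbol $\#$. Let $\triangleright\in\Omega$ be the initial content of the start cell. A step is described by a local rule $f:\Omega^3\to\Omega$. The rule preserves $\#$, and a head moving onto $\#$ disappears.

Write $h$ configurations of width $w$ one after another. For $\beta\in\Omega$, let the binary digits of $X_\beta\in\mathbb N$ mark the positions holding $\beta$. With short unknowns $h\ge1$, $\ell$ and $w\ge\ell+3$, and with $X\preceq Y$ meaning $X\mathbin{\&}Y=X$, impose the following conditions.

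1. $\sum_\beta X_\beta=2^{wh}-1$, and $X_\beta\mathbin{\&}X_\gamma=0$ for $\beta\ne\gamma$.
2. The numbers $Y_\beta=X_\beta\bmod 2^w$ satisfy $Y_\#=1+2^{w-1}$, $Y_\triangleright=2$, $Y_1=4a$ and $Y_0+Y_1=4(2^\ell-1)$. All other $Y_\beta$ vanish, except possibly $Y_{0'}$ and $Y_{1'}$.
3. $(2^wX_\#\bmod 2^{wh})\preceq X_\#$, and for all $\beta,\gamma,\delta\in\Omega$,
$$\Big(2^w\big((2X_\beta)\mathbin{\&}X_\gamma\mathbin{\&}\lfloor X_\delta/2\rfloor\big)\bmod 2^{wh}\Big)\preceq X_{f(\beta,\gamma,\delta)}.$$
4. $X_\beta>0$ for some $\beta$ containing an accepting state.

The first condition says that the $X_\beta$ encode a word of length $wh$. The second says that its first row is an initial configuration for $a$, enclosed in borders. The third says that each further row follows from the previous one. Hence the system is solvable exactly when $\mathcal M$ accepts $a$.

For a run of $\tau$ steps, $w$, $h$ and $\ell$ can be taken polynomial in $\langle a\rangle+\tau$. By Lemmas 6 and 8, the system is a concise relation in $a,w,h,\ell$ and the $X_\beta$. Take its polynomial, regard all variables other than $a$ as unknowns, and write each integer unknown as a difference of two natural ones. ∎

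## 4 Exponentiation and base $t$ division

The usual definition of exponentiation checks the index of a Pell solution $(x,y)$ by means of a second solution whose index is a multiple of $y$. That solution is too large for us. We use instead a unit of a cubic order, which can be reduced modulo $y^2$ in two ways with the same exponent. Recurrences of order three were studied in connection with Diophantine representations by Vsemirnov [29]. The next lemma is classical in nature, and we include its proof.

**Lemma 9.** *Let $v\ge0$ and $u\ge100(v+1)^2$ be integers. Then $f=X^3-uX^2+vX-1$ is irreducible and has a unique real root $\theta$. The elements of norm $1$ in $\mathbb Z[\theta]$ are the powers $\theta^m$ with $m\in\mathbb Z$.*

*Proof.* Since $f(\pm1)\ne0$, the polynomial is irreducible. Its discriminant is
$$u^2v^2-4v^3-4u^3+18uv-27\le-3u^3.$$
So there is exactly one real root, and $f(1)<0<f(u+1)$ gives $1<\theta<u+1$.

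The norm of a non-zero element has the sign of its real value. By Dirichlet's unit theorem, the elements of norm $1$ are therefore the powers of one unit $\eta>1$. The other two conjugates of $\eta$ have modulus $\eta^{-1/2}$, so $|\operatorname{disc}\eta|\le(2\eta)^4\cdot4\eta^{-1}=64\eta^3$. As $\mathbb Z[\eta]$ has finite index in $\mathbb Z[\theta]$, we get $3u^3\le64\eta^3$. If $\theta=\eta^j$ with $j\ge2$, then $3u^3\le64(u+1)^{3/2}$, which is false for $u\ge100$. Hence $\theta=\eta$. ∎

**Lemma 10.** *The functions $\chi_A(k)$ and $\psi_A(k)$, for $A\ge3$ long and $k\ge2$ short, are concise.*

*Proof.* Take unknowns $u,v,e_0,e_1,e_2$, let $f$ and $\theta$ be as in Lemma 9, and put $e(X)=e_0+e_1X+e_2X^2$. Consider the following system.

1. $x>0$, $y>2k$ and $x^2-(A^2-1)y^2=1$.
2. $v\ge0$, $u\ge100(v+1)^2$ and, coefficientwise,
$$f\equiv\big(X-(1+2y)\big)\big(X^2-2A(1-y)X+(1-2y)\big)\pmod{y^2}.$$
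3. $e(\theta)$ has norm $1$.
4. $e(1+2y)\equiv1+2ky\pmod{y^2}$.
5. $e((1-y)\alpha)\equiv(1-ky)\big(x+y\sqrt{A^2-1}\big)\pmod{y^2}$ in $\mathbb Z[\alpha]$.

The norm is a polynomial in the unknowns, and Condition 5 is a pair of polynomial congruences. So the system is concise.

By Condition 2, both $1+2y$ and $(1-y)\alpha$ are roots of $f$ modulo $y^2$. Sending $\theta$ to either of them defines a ring homomorphism from $\mathbb Z[\theta]$ to $\mathbb Z[\alpha]/(y^2)$.

Suppose the system holds. By (P1), $x+y\sqrt{A^2-1}=\alpha^n$ for some $n\ge1$. By Lemma 9, $e(\theta)=\theta^m$ for some $m\in\mathbb Z$. Conditions 4 and 5 become
$$1+2my\equiv1+2ky,\qquad(1-my)\,\alpha^m\equiv(1-ky)\,\alpha^n\pmod{y^2}.$$
The first congruence gives $y\mid2(m-k)$. Squaring the second and cancelling the unit $1-2my\equiv1-2ky$ gives $\alpha^{2(m-n)}\equiv1$. Thus $y^2\mid\psi_A(2(m-n))$, and (P3) yields $y\mid2(m-n)$. Therefore $y\mid2(n-k)$. Since $y>1$ we have $n\ge2$, and so $y\ge5^{n-1}>2n$. Together with $y>2k$, this forces $n=k$.

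Conversely, let $(x,y)=(\chi_A(k),\psi_A(k))$. Condition 1 holds by (P2). The product in Condition 2 has constant term $-1$ modulo $y^2$, so that condition can be met with $v<y^2$ and $u\le101y^4$. Choose $e$ with $e(\theta)=\theta^k$. Then Conditions 3–5 hold, and the $e_i$ have bit size $O(k\log y)$. ∎

*Proof of Lemma 6.* By a case distinction we may assume $x\ge1$ and $k\ge2$. Put $A=\psi_{x+2}(k+1)$, so that $A\ge(2x+3)^k$. Then $q=2Ax-x^2-1$ exceeds $x^k$. Since $\alpha^2-2A\alpha+1=0$, the map $\alpha\mapsto x$ is a homomorphism from $\mathbb Z[\alpha]$ to $\mathbb Z/q\mathbb Z$. This gives Robinson's formula [27]
$$x^k=\big(\chi_A(k)+(x-A)\psi_A(k)\big)\bmod q,$$
and Lemma 10 applies. ∎

It follows that the bit size is a concise function. So are the weight $w$ of a tuple and, for fixed $c$, the number $2^{w^c}$. Thus every quantity of polynomially bounded bit size has a concise upper bound.

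**Computing with polynomials.** When $t$ is large compared with the coefficients, division of integers written in base $t$ mirrors division of polynomials. This observation underlies the base $t$ division method of [7, 5, 22]. Here we use it to perform an operation on all coefficients with one integer division. Similar devices are known for machines with unit-cost division [20] and for generating functions [4].

**Lemma 11.** *Let $F$ be a tame family and $X$ one of its variables. Suppose that evaluation of $F$ is concise whenever the value of $X$ is at least some concise function of the index and the other variables. Then $F$ is accessible.*

*Proof.* Fix the other variables. We have $F(t)\equiv F(x)\pmod{t-x}$. Hence $F(x)=\operatorname{rem}(F(t),t-x)$ as soon as $t-x>2|F(x)|$. By tameness, a large enough $t$ is given by a concise function. ∎

For $F=\sum_if_iX^i$ and $G=\sum_ig_iX^i$ of degree at most $d$ in $X$, define
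$$F^{[d]}(U,V)=\sum_if_iU^iV^{d-i},\qquad(F\odot G)(Z)=\sum_if_ig_iZ^i.$$
The coefficients may involve other variables. Let $\Gamma_d(X)=1+X+\dots+X^d$.

**Lemma 12.** *With $k$ and $d$ short, the family $\Gamma_d$ is accessible, and accessible families are closed under:*

1. *sums, products, $k$-th powers, substitution, and exact division by a non-zero concise integer;*
2. *quotient and remainder on division by an accessible monic $Q\in\mathbb Z[X]$;*
3. *the operations $[X^k]F$, $\ \partial F/\partial X$, $\ F^{[d]}$ and $F\odot G$.*

*Proof.* Item 1 follows from Lemma 6 and $\|FG\|\le\|F\|\,\|G\|$.

For Item 2, write $F=QH+R$ with $\deg_XR<\deg Q$, where we may assume $\deg Q\ge1$. Long division bounds $\|H\|$ and $\|R\|$ by $\|F\|(1+\|Q\|)^{\deg F+1}$, so both families are tame. Substitute integers for the variables other than $X$. For $t>2\|R\|+\|Q\|$ we then have $Q(t)>2|R(t)|$. Hence $R(t)=\operatorname{rem}(F(t),Q(t))$ and $H(t)=(F(t)-R(t))/Q(t)$. Now apply Lemma 11.

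The polynomial $\Gamma_d$ is the quotient of $X^{d+1}$ by $X-1$. The coefficient $[X^k]F$ is the value at $X=0$ of the quotient of $F$ by $X^k$. The derivative is $[Y^1]F(X+Y)$. Finally,
$$F^{[d]}(U,V)=[X^d]\big(F(XU)\,\Gamma_d(XV)\big),\qquad(F\odot G)(Z)=[X^d]\big(F(XZ)\,G^{[d]}(1,X)\big).\qquad∎$$

## 5 The logarithm and the binomial series

Lemma 12 has no operation that divides the $j$-th coefficient by $j$, so it does not directly give the series of the logarithm. However, the product $\odot$ of Fourier coefficients is convolution on the circle. The convolution of two square waves is a triangle wave, which is locally a linear function of the angle. The angle, in turn, is a logarithm.

Let $N\in\mathbb N$, $n=2N+1$ and $c_j=\binom{2j}j4^{-j}$. Define the smoothed square wave
$$s(\omega)=\cos\omega\sum_{j=0}^Nc_j\sin^{2j}\omega=\sum_{k\text{ odd},\ |k|\le n}a_ke^{ik\omega}.$$
Its Fourier coefficients $a_k=a_{-k}$ are rational. Put
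$$\Lambda_N(y)=\sum_{k\text{ odd},\ |k|\le n}(-1)^{(k-1)/2}\,a_k^2\,y^k .$$

**Lemma 13.** *For $1\le y\le1.01$, we have $\big|\Lambda_N(y)-\tfrac2\pi\ln y\big|\le3\cdot2^{-N/20}$.*

*Proof.* Let $q(\omega)=\operatorname{sgn}(\cos\omega)$ and $E=s-q$. The $c_j$ are positive and decreasing, and $\sum_jc_jz^j=(1-z)^{-1/2}$. Hence $|s|\le1$ and $|E(\omega)|\le\sin^{2N+2}\omega$.

Let $J$ be the union of the two open arcs of radius $\pi/6$ centred at $\pm\pi/2$, and let $\varepsilon=(3/4)^{N+1}$. Outside $J$ we have $|E|\le\varepsilon$. On each arc of $J$, the function $E$ is odd about the centre.

Write $(f*g)(\varphi)=\frac1{2\pi}\int_0^{2\pi}f(\omega)g(\varphi-\omega)\,d\omega$, and consider
$$T(\varphi)=\sum_ka_k^2e^{ik\varphi}=(s*s)(\varphi)=(q*q+2\,E*q+E*E)(\varphi).$$
Let $\pi/3\le\varphi\le2\pi/3$. Then $(q*q)(\varphi)=1-2\varphi/\pi$. The points $\omega$ and $\varphi-\omega$ never both lie in $J$, which gives $|(E*E)(\varphi)|\le\varepsilon$. For the same reason, $q(\varphi-\omega)$ is constant as $\omega$ runs through either arc of $J$. These arcs therefore contribute zero to $E*q$, and $|(E*q)(\varphi)|\le\varepsilon$. So the entire function $h(\beta)=T(\pi/2-\beta)-2\beta/\pi$ satisfies
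$$|h(\beta)|\le3\varepsilon\qquad\text{for real }\beta\text{ with }|\beta|\le\pi/6.\tag{1}$$

Put $\lambda=\ln y\in[0,1/100]$. Since $e^{ik(\pi/2-i\lambda)}=i^ky^k$, we have
$$h(i\lambda)=i\big(\Lambda_N(y)-\tfrac2\pi\ln y\big).$$
For $\lambda=0$ the claim follows from (1). For $\lambda>0$ we use a standard rotation argument. Consider the square with centre $i\lambda$ whose lower side is the real segment $[-\lambda,\lambda]$. Parseval's identity gives $\sum_ka_k^2\le1$, so $|h|\le e^{2n\lambda}+1\le2e^{2n\lambda}$ on this square.

Apply the maximum principle to $\zeta\mapsto\prod_{r=0}^3h(i\lambda+i^r\zeta)$. When $i\lambda+\zeta$ is on the boundary of the square, one of the four arguments is on its lower side, where (1) applies. Therefore
$$|h(i\lambda)|^4\le3\varepsilon\cdot8e^{6n\lambda}\le24\big(\tfrac34e^{0.12}\big)^{N+1}\le24\cdot2^{-N/5},$$
because $\frac34e^{0.12}<0.85<2^{-1/5}$. Taking fourth roots finishes the proof. ∎

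**Lemma 14.** *For $N$ short and $w,v\ge1$ long, the function $4\cdot256^N(wv)^n\Lambda_N(w/v)$ is integer-valued and concise.*

*Proof.* By Lemma 12, the following families are accessible:
$$C_N(Z)=[X^N]\,\Gamma_N^{[N]}\big(Z(1+X)^2,\,X\big)=\sum_{j=0}^N\binom{2j}jZ^j,$$
$$H_N(U)=(U+1)\,C_N^{[N]}\big(-(U-1)^2,\,16U\big).$$
For $U=e^{2i\omega}$ we have $U+1=2e^{i\omega}\cos\omega$ and $-(U-1)^2=4U\sin^2\omega$. Hence $H_N(e^{2i\omega})=2\cdot16^Ne^{in\omega}s(\omega)$, that is, $[U^m]H_N=2\cdot16^Na_{2m-n}$. The function in the statement therefore equals
$$(-1)^{N+1}\,(H_N\odot H_N)^{[n]}(-w^2,v^2).\qquad∎$$

*Proof of Lemma 7.* Let $x\ge1$ and $t\ge200x^{k+1}$ be integers. We first show that
$$W=\sum_{j=0}^k\binom xjt^{k-j}$$
is a concise function of $(k,x,t)$. Put $\xi=t^k(1+1/t)^x$. Then
$$0\le\xi-W\le2x^{k+1}/t\le0.01,\qquad t^k\le W\le\xi\le1.01\,t^k.$$
Introduce a short unknown $N$ with $2^N\ge(300(x+1)t^k)^{20}$. The least such $N$ is polynomially bounded. For an integer $w$ with $t^k\le w\le1.01\,t^k$, let
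$$\delta(w)=t^k\,\big|\Lambda_N(w/t^k)-x\,\Lambda_N(1+1/t)\big|.$$
By Lemma 13, $\delta(w)$ differs from $\frac2\pi t^k|\ln w-\ln\xi|$ by at most $0.01$. By the mean value theorem, $t^k|\ln w-\ln\xi|$ lies between $|w-\xi|/1.01$ and $|w-\xi|$. Thus $\delta(W)\le0.02$. For $w\ne W$ we have $|w-\xi|\ge0.99$, and so $\delta(w)\ge0.6$.

Hence $W$ is the unique integer $w$ in this range with $\delta(w)\le0.1$. After clearing denominators, this test is concise by Lemma 14.

Now $\binom xk=W\bmod t$ is concise. So is $k!$, by Robinson's identity [27]: $k!=\lfloor x^k/\binom xk\rfloor$ for $x>(2k)^{k+1}$. The family
$$R_k(X,T)=k!\sum_{j=0}^k\binom XjT^{k-j}$$
has integer coefficients, degree $k$ and norm at most $(k+1)!$, and $R_k(x,t)=k!\,W$ for $x$ and $t$ as above. Apply Lemma 11 first to $T$, treating $x\ge1$ as an index, and then to $X$. This shows that $R_k$ is accessible. Finally $B_k=R_k^{[k]}(1,Z)$, where the homogenisation is in $T$. ∎

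In particular, the family $(X)_k=[Z^k]B_k$ is accessible. We can now tabulate the values of a polynomial.

**Lemma 15.** *If $G\in\mathbb Z[X]$ is accessible and $M$ is short, then $\sum_{j=0}^MG(j)Z^j$ is accessible.*

*Proof.* Let $Q=(X)_{M+1}$ and $F=G(X)\,Q'(X)\,B_M(X,Z-1)$. For $0\le j\le M$ we have $F(j,Z)=M!\,G(j)\,Q'(j)\,Z^j$. By Lagrange interpolation, the remainder of $F$ modulo $Q$ is
$$M!\sum_{j=0}^MG(j)\,Z^j\,\frac{Q(X)}{X-j}.$$
Take its coefficient of $X^M$ and divide by $M!$. Each step preserves accessibility, by Lemma 12. ∎

## 6 From prime divisors to binary digits

Suppose that $r_j\in\mathbb Z[1/j]$ for $1\le j\le2N$. A prime $p\in(N,2N]$ can occur only in the denominator of $r_p$. So partial fractions recover from $\sum_jr_j$, modulo $1$, the subsum over any set of such primes. We will take $r_p$ very close to $2^{-L}t^p$, so that this subsum spells out the set in base $t$.

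Sums of fractions modulo $1$ are a familiar tool for leaving Chinese remainder representation [14]. The approximation of $1/2$ by integer polynomials, which we also use, is classical [10].

**Lemma 16.** *For $N\ge1$ short and $\sigma\ge1$ long with $\gcd(\sigma,N!)=1$, let $\mathcal P$ be the set of primes $p\le2N$ dividing $\sigma$. Then the family $\Pi_{N,\sigma}(X)=\sum_{p\in\mathcal P}X^p$ is accessible.*

*Proof.* The family is tame. By Lemma 11, it suffices to evaluate it at integers $t\ge2$. Let $M=2N$, and introduce a short unknown $L$ with $2^L\ge t^{M+1}$. Note that $\Pi_{N,\sigma}(t)<2^L$. Put $K=3NL$ and $d=KL$, and define
$$g(U)=\Big(\frac{1-(1-2U)^K}{2}\Big)^L .$$
This is an accessible integer polynomial of degree $d$. For $2\le j\le M$ we have $0\le(1-2/j)^K\le e^{-3L}$, and therefore
$$1-Le^{-3L}\le2^Lg(1/j)\le1.\tag{2}$$

The integer polynomial $u(X)=\big(M!-(M-X)_M\big)/X$ is accessible, and $u(j)=M!/j$ for $1\le j\le M$. Put $D=(M!)^d$ and $G(X)=g^{[d]}(u(X),M!)$. Then $G(j)=D\,g(1/j)$ for these $j$. By Lemma 15, the integer $C=\sum_{j=1}^MG(j)t^j$ is concise, and
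$$\frac CD=\sum_{j=1}^Mt^jg(1/j).$$

Introduce unknowns $D_1,D_2\ge1$ and $C_1,C_2$, subject to
$$D=D_1D_2,\quad D_1\mid\sigma^d,\quad\gcd(D_2,\sigma)=1,\quad C=C_1D_2+C_2D_1,\quad0\le C_1<D_1 .$$
Every $p\in\mathcal P$ exceeds $N$, so it divides $M!$ exactly once. The first three conditions thus say precisely that $D_1=\prod_{p\in\mathcal P}p^d$ and $D_2=D/D_1$. These two numbers are coprime, so $C_1$ and $C_2$ exist and are unique. All four unknowns have polynomially bounded bit size.

Let $\rho=\sum_{p\in\mathcal P}t^pg(1/p)$. Then
$$\frac{C_1}{D_1}-\rho=\sum_{\substack{1\le j\le M\\ j\notin\mathcal P}}t^jg(1/j)-\frac{C_2}{D_2}.$$
The denominator of the left-hand side divides $D_1$. The denominator of the right-hand side is coprime to $D_1$, since no $p\in\mathcal P$ divides any other $j\le M$. Hence both sides are integers. By (2) we have $0\le\rho<1$, and so $C_1/D_1=\rho$.

Using (2) once more,
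$$0\le\Pi_{N,\sigma}(t)-2^L\rho\le2^LLe^{-3L}<1.$$
Therefore $\Pi_{N,\sigma}(t)=\lceil2^LC_1/D_1\rceil$. ∎

It remains to close the gaps between the primes. We use the following consequence of Ingham's bound $O(p^{5/8+\varepsilon})$ on the gap after a prime $p$.

**Theorem 17** (Ingham [16]). *For all sufficiently large $x$, the interval $(x,\,x+x^{0.65}]$ contains a prime.*

*Proof of Lemma 8.* For short $n\ge1$ put $N=n^3$. Split $(N,2N]$ into the intervals $I_i=(N+in^2,\,N+(i+1)n^2]$ for $0\le i<n$. The family
$$\Phi_n(X,T)=X^{N+1}\,\Gamma_{n^2-1}(X)\,\Gamma_{n-1}(TX^{n^2})=\sum_{i<n}T^i\sum_{j\in I_i}X^j$$
is accessible. For $\sigma\ge1$ coprime to $N!$, form the product $\Pi_{N,\sigma}\odot\Phi_n$ with respect to $X$ and evaluate it at $1$. By Lemmas 12 and 16, this gives the accessible family
$$F_{n,\sigma}(T)=\sum_{i<n}d_iT^i,$$
where $d_i$ is the number of primes in $I_i$ that divide $\sigma$.

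Call $\sigma$ an *$n$-code* if $\sigma\ge1$, $\gcd(\sigma,N!)=1$ and $(F_{n,\sigma}\odot F_{n,\sigma})(1)=F_{n,\sigma}(1)$. This is a concise relation. The last equation reads $\sum_id_i^2=\sum_id_i$, so it says that every $d_i$ is $0$ or $1$.

We claim that $z=x\mathbin{\&}y$ if and only if there are $n\ge1$ and $n$-codes $\sigma,\sigma'$ with
$$x=F_{n,\sigma}(2),\qquad y=F_{n,\sigma'}(2),\qquad z=(F_{n,\sigma}\odot F_{n,\sigma'})(2).$$
If these equations hold, the coefficients of the two polynomials are the binary digits of $x$ and $y$. So $z=x\mathbin{\&}y$.

Conversely, $(2n^3)^{0.65}\le n^2$ for large $n$. By Theorem 17, there is therefore a constant $n_0$ such that every $I_i$ contains a prime $p_i$ whenever $n\ge n_0$. Take $n=\max(n_0,\langle x\rangle,\langle y\rangle)$. Let $\sigma$ be the product of the $p_i$ for which the $i$-th binary digit of $x$ is $1$, and define $\sigma'$ from $y$ in the same way. These are $n$-codes of bit size $O(n\log n)$, and they satisfy the equations. ∎

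This completes the proof of Theorem 2.

## 7 Quartic equations and parametric Presburger arithmetic

We now derive Theorem 3. The passage to two parameters combines Gödel's coding of sequences with the observation of Glivický and Pudlák [12], also used in [6], that two scalar multiplications can simulate several on a bounded range.

*Proof of Theorem 3.* Items 2 and 3 each imply Item 1, since a small solution can be guessed and checked.

**From Item 1 to Item 2.** Take a universal non-deterministic machine that, on the Cantor code of $(e,a)$, simulates the $e$-th machine on $a$, with polynomial slowdown for each fixed $e$. Let $P(z,\mathbf y)$ be its polynomial from Theorem 2. For a suitable constant $e$, the set $S$ is represented with small solutions by
$$P(z,\mathbf y)=0\ \land\ 2z=(e+a)(e+a+1)+2a .$$
Move negative terms to the other side, and introduce an unknown for each subterm. We obtain a system in unknowns $y_1,\dots,y_r\in\mathbb N$, consisting of linear equations in $(a,y_1,\dots,y_r)$ and of equations $y_iy_j=y_k$. The numbers of unknowns and equations do not depend on $S$. The sum of the squares of these equations has degree at most $4$.

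**From Item 1 to Item 3.** Start from the same system, and put $q_i=1+it^2$. Keep the linear equations. For each $i$, add the constraints
$$0\le y_i<t,\qquad s\equiv y_i\pmod{q_i}.$$
Replace each equation $y_iy_j=y_k$ with
$$s\,y_j\equiv y_k\pmod{q_i}.$$
With one fresh unknown for its quotient, each congruence is a linear equation over $\mathbb Z[s,t]$.

The new constraints imply $y_iy_j\equiv y_k\pmod{q_i}$. Both sides lie in $[0,t^2)$, so they are equal. Conversely, given a solution of the original system, let $t$ be the least multiple of $r!$ exceeding all $y_i$. The $q_i$ are then pairwise coprime. The Chinese remainder theorem supplies $s$ with $0\le s<q_1\cdots q_r$, and all unknowns have polynomial bit size.

**One parameter does not suffice.** Let $S$ consist of the numbers $2^e(2b+1)$, with $e,b\in\mathbb N$, such that the $e$-th deterministic Turing machine halts on the empty input within $\langle b\rangle$ steps. This set is in P. Suppose that it is represented by a system $\varphi(a,t,\mathbf x)$ that is linear over $\mathbb Z[t]$. Then the $e$-th machine halts exactly when
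$$\varphi(a,t,\mathbf x)\ \land\ a=2^e(2b+1)\ \land\ b\ge0$$
is satisfiable. For each $e$, this is a formula of one-parametric Presburger arithmetic, whose satisfiability problem is decidable [5, 22]. This contradicts the undecidability of the halting problem. ∎

## References

1. L. Adleman and K. Manders. Computational complexity of decision procedures for polynomials. *FOCS*, 1975.
2. L. Adleman and K. Manders. Diophantine complexity. *FOCS*, 1976.
3. I. Barros, M. Cadilhac and G. A. Pérez. NEXP-completeness of existential Presburger arithmetic with divisibility. arXiv:2606.14167, 2026.
4. A. Barvinok and K. Woods. Short rational generating functions for lattice point problems. *J. Amer. Math. Soc.* 16, 2003.
5. T. Bogart, J. Goodrick and K. Woods. Parametric Presburger arithmetic: logic, combinatorics, and quasi-polynomial behavior. *Discrete Analysis*, 2017.
6. T. Bogart, J. Goodrick, D. Nguyen and K. Woods. Parametric Presburger arithmetic: complexity of counting and quantifier elimination. *Math. Log. Q.* 65, 2019.
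7. S. Chen, N. Li and S. V. Sam. Generalized Ehrhart polynomials. *Trans. Amer. Math. Soc.* 364, 2012.
8. M. Davis. Hilbert's tenth problem is unsolvable. *Amer. Math. Monthly* 80, 1973.
9. M. Davis, H. Putnam and J. Robinson. The decision problem for exponential Diophantine equations. *Ann. of Math.* 74, 1961.
10. Le Baron O. Ferguson. *Approximation by Polynomials with Integral Coefficients*. AMS, 1980.
11. J. von zur Gathen and M. Sieveking. A bound on solutions of linear integer equalities and inequalities. *Proc. Amer. Math. Soc.* 72, 1978.
12. P. Glivický and P. Pudlák. A wild model of linear arithmetic and discretely ordered modules. *Math. Log. Q.* 63, 2017.
13. E. M. Gurari and O. H. Ibarra. An NP-complete number-theoretic problem. *J. ACM* 26, 1979.
14. W. Hesse, E. Allender and D. A. M. Barrington. Uniform constant-depth threshold circuits for division and iterated multiplication. *J. Comput. Syst. Sci.* 65, 2002.
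15. B. R. Hodgson and C. F. Kent. A normal form for arithmetical representation of NP-sets. *J. Comput. Syst. Sci.* 27, 1983.
16. A. E. Ingham. On the difference between consecutive primes. *Quart. J. Math.* 8, 1937.
17. J. P. Jones and Yu. Matiyasevich. Register machine proof of the theorem on exponential Diophantine representation of enumerable sets. *J. Symb. Log.* 49, 1984.
18. J. P. Jones, D. Sato, H. Wada and D. Wiens. Diophantine representation of the set of prime numbers. *Amer. Math. Monthly* 83, 1976.
19. H. Lipmaa. On Diophantine complexity and statistical zero-knowledge arguments. *ASIACRYPT*, 2003.
20. K. Lürwer-Brüggemeier and M. Ziegler. On faster integer calculations using non-arithmetic primitives. *Unconventional Computation*, 2008.
21. K. Manders and L. Adleman. NP-complete decision problems for binary quadratics. *J. Comput. Syst. Sci.* 16, 1978.
22. A. Mansutti and M. R. Starchak. One-parametric Presburger arithmetic has quantifier elimination. *MFCS*, 2025.
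23. Yu. Matiyasevich. Enumerable sets are Diophantine. *Dokl. Akad. Nauk SSSR* 191, 1970.
24. OpenAI. Single-fold Diophantine representations. Preprint, github.com/openai/math, 2026.
25. C. Pollett. On the bounded version of Hilbert's tenth problem. *Arch. Math. Logic* 42, 2003.
26. V. R. Pratt. Every prime has a succinct certificate. *SIAM J. Comput.* 4, 1975.
27. J. Robinson. Existential definability in arithmetic. *Trans. Amer. Math. Soc.* 72, 1952.
28. Z.-W. Sun. On Hilbert's tenth problem over the integers with few unknowns. arXiv:2609.01594, 2026.
29. M. A. Vsemirnov. Diophantine representations of linear recurrences, I. *Zap. Nauchn. Sem. POMI* 227, 1995.
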